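\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gld}{gldim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Db}{\mathrm{D}^b}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
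\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Noncommutative resolutions of discriminants]{Noncommutative resolutions of discriminants for all complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every complex reflection group, the coordinate ring of the reflection arrangement gives a noncommutative resolution of the discriminant. We also prove the case of Kawamata's DK conjecture in which the boundary coefficients of a pair of quotient type are lowered.
\end{abstract}

\maketitle

\section*{Introduction}

We work over $\C$. A reflection is a linear map of finite order whose fixed space is a hyperplane. Reflexive and projective modules are finitely generated.

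Let $V$ be a vector space of dimension $n$, let $G\subset\GL(V)$ be a finite group, and put $S=\C[V]$ and $R=S^G$. If $G$ contains no reflection, then the skew group algebra $S\#G$ is isomorphic to $\End_R(S)$ by Auslander's theorem \cite{Aus}. Thus $\End_R(S)$ is a \emph{noncommutative resolution} (NCR for short) of $R$, that is, the endomorphism ring of a finitely generated faithful module which has finite global dimension \cite{DITV}. The indecomposable summands of $S$ correspond to the irreducible representations of $G$. This is the algebraic form of the McKay correspondence.

Suppose instead that $G\neq1$ is generated by reflections. Then $R$ is a polynomial ring, and the singular object is the discriminant. For each reflecting hyperplane $H$, let $\alpha_H$ be a linear form defining $H$, and let $m_H$ be the order of its pointwise stabilizer $G_H$. Put
$$z=\prod_H\alpha_H\in S,\qquad \Delta=\prod_H\alpha_H^{m_H}\in R.$$
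Buchweitz, Faber and Ingalls asked for an analogue of Auslander's theorem for such groups \cite{BFI18}. Their work and that of May \cite{May} lead to the following question.

\begin{ques}\label{question}
Is $\End_{R/(\Delta)}(S/(z))$ an NCR of $R/(\Delta)$ for every complex reflection group $G$? Which representations of $G$ index the indecomposable summands of $S/(z)$?
\end{ques}

The answer is known when all reflections have order two.

\begin{thm}\cite[Theorems A and D]{BFI20}\label{BFI}
Suppose that $m_H=2$ for all $H$. Let $A=S\#G$, and let $e\in\C G$ be the idempotent of the trivial representation. Then $\End_{R/(\Delta)}(S/(z))\cong A/AeA$, and this ring has global dimension at most $n$.
\end{thm}

It is also shown in \cite{BFI20} that $A/AeA$ is not an endomorphism ring over $R/(\Delta)$ when some $m_H\geq3$. May answered Question \ref{question} for the groups $G(m,p,2)$ by computing matrix factorizations. He left open the exceptional groups of rank two and the groups of higher rank \cite[Section 1]{May}.

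We answer Question \ref{question} for all complex reflection groups, without using their classification.

\begin{thm}[Theorem \ref{main}]\label{intro-main}
Let $G\neq1$ be a complex reflection group. Then $\End_{R/(\Delta)}(S/(z))$ is an NCR of $R/(\Delta)$. Its global dimension is $n$ if $G$ has at least two reflecting hyperplanes. The indecomposable summands of $S/(z)$ are the pairwise nonisomorphic modules $(S/(z)\otimes\rho)^G$, where $\rho\neq\det$ runs over the irreducible representations on which every reflection $g$ has its eigenvalues in $\{1,\det g\}$.
\end{thm}

The proof compares $G$ with a reflection group $G'$ which has the same discriminant and reflections of smaller orders. A reflexive module over either skew group algebra is determined by linear data at the height one primes of $R$, as in the correspondence between orbifold and parabolic bundles \cite{Bis}. Relabelling these data gives functors in both directions, and the main point is that they preserve projective modules (Theorem \ref{comparison}).

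The existence of $G'$ is known from the classification, see \cite{OS, BMR} and \cite[Theorem 2.2]{Bes}. Groups with the same discriminant were related by Dunkl connections in \cite[Section 5]{CHL}. To compare modules we apply Dunkl operators \cite{DO} to elements of lowest degree. This device comes from category $\cO$ for rational Cherednik algebras \cite{GGOR}, and related arguments appear in \cite{BC, Los}. The last step, from projective modules to modules over $R/(\Delta)$, follows \cite{Eis, BFI20}.

The same comparison has an application in birational geometry. Kawamata conjectured that an inequality between the log canonical divisors of two pairs of quotient type gives a fully faithful functor between the derived categories of their stacks \cite[Conjecture 4.1(2)]{Kaw17}. Counterexamples to the general statement have been announced in \cite{ZZ}. The first basic case is that of two boundaries on the same variety, which Kawamata proved for toroidal pairs, where the stabilizers are abelian \cite[Theorem 4.2(1)]{Kaw05}. We prove this case in every dimension and for all stabilizers.

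\begin{thm}[Theorem \ref{DK}]
Let $(X,B)$ be a quasi-projective pair of quotient type, and let $B'\leq B$ be a divisor with coefficients in $\{1-1/r\mid r\in\Z_{>0}\}$. Then $(X,B')$ is of quotient type. If $\cX$ and $\cX'$ are the stacks of $(X,B)$ and $(X,B')$, then there is a fully faithful functor $\Db(\coh\cX')\to\Db(\coh\cX)$.
\end{thm}

\section{Noncommutative resolutions of discriminants}

\subsection{Reflexive modules and their weights}

Let $T$ be a normal affine domain with fraction field $K$. A \emph{type} is a function $r$ from the height one primes of $T$ to $\Z_{>0}$ which equals $1$ at all but finitely many primes.

\begin{defn}
A \emph{parabolic module} of type $r$ is a reflexive $T$-module $E$ together with a chain of $T_\p$-modules
$$E_\p=E^\p_0\supseteq E^\p_1\supseteq\dots\supseteq E^\p_{r(\p)}=\p E_\p$$
for each height one prime $\p$. Morphisms are the $T$-linear maps which preserve the chains. This category is denoted by $\Par(r)$. An integer $j$ is a \emph{weight} of $E$ at $\p$ if $E^\p_j\neq E^\p_{j+1}$.
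\end{defn}

Each chain has an \emph{adapted basis}. This is a basis $(e_l)$ of $E_\p$, with weights $0\leq a_l<r(\p)$, such that $E^\p_j$ is generated by $\p E_\p$ and the $e_l$ with $a_l\geq j$.

Let $L/K$ be a finite Galois extension with group $\Gamma$, and let $U$ be the integral closure of $T$ in $L$. Let $r(\p)$ be the ramification index at $\p$, and let $J_\p$ be the Jacobson radical of the semilocal Dedekind domain $U_\p=U\otimes_TT_\p$. The next lemma is standard, and we include its proof to fix conventions.

\begin{lem}\label{parabolic}
The functor $M\mapsto\big(M^\Gamma,\ (J_\p^jM_\p)^\Gamma\big)$ is a $T$-linear equivalence from the category of $U\#\Gamma$-modules which are reflexive over $U$ to $\Par(r)$. Its inverse is given, in terms of an adapted basis, by
\begin{equation}\label{inverse}
M_\p=\sum_{j=0}^{r(\p)-1}J_\p^{-j}E^\p_j=\bigoplus_lJ_\p^{-a_l}e_l\ \subset\ L\otimes_TE.
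\end{equation}
\end{lem}

\begin{proof}
By Galois descent, $M\otimes_TK=L\otimes_TM^\Gamma$. A reflexive module is the intersection of its localizations at the height one primes of $T$, and finitely many of these lattices can be changed at will. So we may fix $\p$ and compare $\Gamma$-stable $U_\p$-lattices with chains. Write $J=J_\p$ and $r=r(\p)$.

We have $J^r=\p U_\p$ and $(J^i)^\Gamma=\p^{\lceil i/r\rceil}T_\p$ for all $i\in\Z$. Hence the lattice \eqref{inverse} gives back the chain from which it was built.

Conversely, let $M_\p$ be a $\Gamma$-stable lattice, and let $\q$ be a prime of $U$ over $\p$. The inertia group of $\q$ is cyclic of order $r$, and acts on $\q U_\q/\q^2U_\q$ by a faithful character $\psi$. By the exactness of invariants and Galois descent for the residue fields, $(J^jM_\p)^\Gamma$ spans the inertia invariants of $\q^jM_\q/\q^{j+1}M_\q$. So the image of $J^{-j}(J^jM_\p)^\Gamma$ in $M_\q/\q M_\q$ is the $\psi^{-j}$-eigenspace. Nakayama's lemma now gives $M_\p=\sum_{j=0}^{r-1}J^{-j}(J^jM_\p)^\Gamma$.
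\end{proof}

We identify the two categories in Lemma \ref{parabolic}. Both constructions commute with flat base change. In particular, adapted bases may be computed \'etale locally, or in the analytic local ring at a general point of the divisor of $\p$.

Now let $r\leq m$ be two types. For each $\p$, choose integers
$$0=i_\p(0)<i_\p(1)<\dots<i_\p(r(\p))=m(\p),$$
and put $I_\p=\{i_\p(a)\mid0\leq a<r(\p)\}$ and $I=(I_\p)_\p$. We define two functors
$$\iota:\Par(r)\to\Par(m),\qquad\theta:\Par(m)\to\Par(r).$$
They keep the underlying $T$-module, and their effect on the chains is
$$(\iota E)^\p_j=E^\p_{\min\{a\,\mid\, i_\p(a)\geq j\}},\qquad(\theta F)^\p_a=F^\p_{i_\p(a)}.$$

\begin{lem}\label{adjoint}
\begin{enumerate}
\item An adapted basis of $E$ with weights $a_l$ is an adapted basis of $\iota E$ with weights $i_\p(a_l)$.
\item We have $\Hom(\iota E,F)=\Hom(E,\theta F)$ and $\theta\iota E=E$. In particular, $\iota$ is fully faithful.
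\item If the weights of $F$ at each $\p$ lie in $I_\p$, then $\iota\theta F=F$.
\end{enumerate}
\end{lem}

\begin{proof}
A map is a morphism $\iota E\to F$ if and only if it sends $E^\p_a$ into $F^\p_j$ whenever $i_\p(a-1)<j\leq i_\p(a)$. It suffices to impose this for $j=i_\p(a)$, which gives the adjunction. The other statements are read off from the definitions.
\end{proof}

\subsection{Admissible extensions}\label{setup}

In the rest of this section $G\subset\GL(V)$ is a complex reflection group. Put $A=S\#G$ and $X=\Spec R$, and let $K$ be the fraction field of $R$. We refer to \cite[Chapter 6]{OT} for the following facts.

The ring $S$ is free over the polynomial ring $R$. For a $G$-orbit $c$ of reflecting hyperplanes, put $m_c=m_H$ for $H\in c$, and
$$z_c=\prod_{H\in c}\alpha_H,\qquad\Delta_c=z_c^{m_c}.$$
Then $\Delta_c$ is a prime element of $R$. The polynomial $z_c$ is a semi-invariant, on which $G_H$ acts by $\det^{-1}$ if $H\in c$ and trivially otherwise. The map $V\to X$ is \'etale over $X^\circ=\{\Delta\neq0\}$, and has ramification index $m_c$ at $(\Delta_c)$. In subscripts and superscripts we write $c$ for the prime $(\Delta_c)$.

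An $A$-module is projective if and only if it is projective over $S$. The graded projective $A$-modules are, up to shifts of their summands, the modules $S\otimes\rho$ with $\rho$ a representation of $G$. If $G_H$ acts on $v\in\rho$ by $\det^j$, then $\alpha_H^jv$ is $G_H$-invariant. Hence the weights of $S\otimes\rho$ at $c$ are those $0\leq j<m_c$ for which $\det^j$ occurs in $\rho|_{G_H}$, where $H\in c$. We also call them the weights of $\rho$.

Fix integers $1\leq r_c\leq m_c$, and put $r(\p)=1$ at all other primes. Fix sets $I_c$ as above. Let $\Irr_IG$ be the set of irreducible representations of $G$ whose weights at each $c$ lie in $I_c$.

\begin{defn}
A finite Galois extension of $K$, inside a fixed algebraic closure, is \emph{admissible} if its ramification index at each height one prime $\p$ of $R$ is $r(\p)$.
\end{defn}

For example, the field generated over $K$ by the elements $\Delta_c^{1/r_c}$ is admissible. Let $L$ be an admissible extension with group $\Gamma$. Let $U$ be the integral closure of $R$ in $L$, and let $Y^\circ$ be the preimage of $X^\circ$ in $Y=\Spec U$. The map $Y^\circ\to X^\circ$ is \'etale by the purity of the branch locus.

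\begin{lem}\label{grading}
Let $d=|\Gamma|$. The grading of $R$ extends to a $\Gamma$-invariant grading of $U$ by $\frac1d\Z_{\geq0}$, with $U_0=\C$.
\end{lem}

\begin{proof}
Consider the map $\C^\times\times Y^\circ\to X^\circ$ which sends $(\lambda,y)$ to $\lambda^d\cdot\bar y$, where $\bar y$ is the image of $y$. On fundamental groups it lands in the kernel of $\pi_1(X^\circ)\to\Gamma$. So it has a unique lift to $Y^\circ$ which is the identity for $\lambda=1$. The lift is algebraic by the Riemann existence theorem. By uniqueness it is an action of $\C^\times$ which commutes with $\Gamma$. This action preserves the integral closure $U$ of $R$, and gives the grading. Since the domain $U$ is integral over $R$, it has no negative degrees and $U_0=\C$.
\end{proof}

We will use the following analytic coordinates. Let $H\in c$, and choose a general point of $H$. Put $x=\alpha_H$, and complete it to a basis of $V^*$ by $G_H$-invariant forms $y=(y_2,\dots,y_n)$. Near the image of the point, $X$ has coordinates $(t,y)$. Near a point of $Y$ above it, $Y$ has coordinates $(w,y)$. They are related by
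\begin{equation}\label{coords}
x^{m_c}=t=w^{r_c}.
\end{equation}

\subsection{Dunkl operators and the largest admissible extension}

For a representation $\tau$ of $\Gamma$, the trivial connection on $U\otimes\tau$ descends to a flat connection on $(U\otimes\tau)^\Gamma$ over $X^\circ$. Let $\cL_\tau$ be its local system of horizontal sections. The local systems $\cL_\tau$ with $\tau\in\Irr\Gamma$ are irreducible and pairwise nonisomorphic.

For $H\in c$, let $\varepsilon_{H,j}\in\C G_H$ be the idempotent of the character $\det^j$. Put
\begin{equation}\label{parameters}
k_{c,\,i_c(a)}=\frac{m_c\,a}{r_c}-i_c(a)\quad(0\leq a<r_c),\qquad\kappa_H=\sum_{j\in I_c}k_{c,j}\,\varepsilon_{H,j}.
\end{equation}
For a representation $\rho$ of $G$, the Knizhnik--Zamolodchikov connection on $S[z^{-1}]\otimes\rho$ is
$$\nabla^\rho=d+\sum_H\frac{d\alpha_H}{\alpha_H}\otimes\rho(\kappa_H).$$
It is flat and $G$-invariant, and it has regular singularities; see \cite[Section 4]{BMR} and \cite[Section 5]{GGOR}. So it descends to $X^\circ$, where it defines a local system $\cK_\rho$ of rank $\dim\rho$.

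\begin{prop}\label{lowest}
For every $\tau\in\Irr\Gamma$, there exist $\rho\in\Irr_IG$ and a surjection $\cK_\rho\to\cL_\tau$.
\end{prop}

\begin{proof}
Let $E=(U\otimes\tau)^\Gamma$, and let $M=\iota(U\otimes\tau)$. This is a reflexive $A$-module with $M[z^{-1}]=S[z^{-1}]\otimes_RE$. The connection on $E$ pulls back to a $G$-invariant connection $\nabla$ on $M[z^{-1}]$. The construction of $M$ is compatible with the $\C^\times$-action of Lemma \ref{grading}. Hence $M$ is graded, and $\nabla_\xi$ has degree $-1$ for each $\xi\in V$.

We claim that $M$ is stable under the operators
\begin{equation}\label{operators}
D_\xi=\nabla_\xi-\sum_H\frac{\alpha_H(\xi)}{\alpha_H}\,\kappa_H\quad(\xi\in V),\qquad\frac1{\alpha_H}\,\varepsilon_{H,j}\quad(H\in c,\ j\notin I_c).
\end{equation}
Here $\C G$ acts through the $A$-module structure. These operators preserve $M[z^{-1}]$, and $M$ is reflexive. So it suffices to show that they create no pole at a general point of a hyperplane $H\in c$.

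Use the coordinates \eqref{coords}. Choose a basis $(s_l)$ of $\tau$ consisting of eigenvectors of the inertia group. For suitable $0\leq a_l<r_c$, the sections $e_l=w^{a_l}s_l$ form an adapted basis of $E$ with weights $a_l$. They satisfy $\nabla e_l=\frac{a_l}{r_c}\frac{dt}te_l$. Put $j_l=i_c(a_l)$. By \eqref{inverse} and Lemma \ref{adjoint}(1), the sections $u_l=x^{-j_l}e_l$ form a local basis of $M$. By \eqref{parameters},
$$\nabla u_l=k_{c,j_l}\frac{dx}x\,u_l,\qquad gu_l=\det(g)^{j_l}u_l\quad(g\in G_H).$$
Let $u=\sum_lh_lu_l$ be an element of $M$, with $h_l$ holomorphic. The group $G_H$ acts trivially on functions modulo $x$. Therefore, modulo $xM$,
$$x\nabla_\xi u\equiv\alpha_H(\xi)\sum_lk_{c,j_l}h_lu_l\equiv\alpha_H(\xi)\,\kappa_Hu,\qquad\varepsilon_{H,j}u\equiv0\quad(j\notin I_c).$$
The terms belonging to other hyperplanes have no pole along $H$. This proves the claim.

Let $\rho$ be an irreducible $G$-submodule of the nonzero component of $M$ of lowest degree. The operators \eqref{operators} have degree $-1$, so they annihilate $\rho$. The second family shows that $\rho\in\Irr_IG$. The first family shows that the multiplication map $S\otimes\rho\to M$ intertwines $\nabla^\rho$ and $\nabla$. This map is $G$-equivariant and nonzero, and $M$ is torsion-free. So it gives a nonzero morphism $\cK_\rho\to\cL_\tau$, which is surjective because $\cL_\tau$ is irreducible.
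\end{proof}

\begin{cor}\label{largest}
There is an admissible extension $L'$ which contains every finite Galois extension of $K$ whose ramification index at each $\p$ divides $r(\p)$.
\end{cor}

\begin{proof}
Let $L$ be admissible with group $\Gamma$. For a fixed $\rho$, consider the $\tau\in\Irr\Gamma$ for which $\cL_\tau$ is a quotient of $\cK_\rho$. The sum of their dimensions is at most $\dim\rho$. By Proposition \ref{lowest},
$$|\Gamma|=\sum_{\tau}(\dim\tau)^2\leq\sum_{\rho\in\Irr_IG}(\dim\rho)^2\leq|G|.$$
So there is an admissible extension $L'$ of maximal degree. Inertia groups are cyclic, so the ramification index of a compositum is the least common multiple of the two indices. Hence the compositum of $L'$ with an extension as in the statement is admissible, and it must equal $L'$.
\end{proof}

Let $G'=\Gal(L'/K)$, let $S'$ be the integral closure of $R$ in $L'$, and put $A'=S'\#G'$. These objects depend on $r$, but not on $I$. From now on we take $L=L'$ and $Y=\Spec S'$.

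\subsection{Comparison of projective modules}

\begin{prop}\label{descent}
For every $\rho\in\Irr_IG$, there is $\tau\in\Irr G'$ such that $S\otimes\rho\cong\iota(S'\otimes\tau)$ and $\cK_\rho\cong\cL_\tau$.
\end{prop}

\begin{proof}
We first compute $\nabla^\rho$ near a general point of $H\in c$, in the coordinates \eqref{coords}. Choose a basis $(v_l)$ of $\rho$ such that $G_H$ acts on $v_l$ by $\det^{j_l}$, where $j_l=i_c(a_l)$. Then
$$\nabla^\rho v_l=k_{c,j_l}\frac{dx}x\,v_l+\sum_p\omega_{pl}\,v_p,$$
with holomorphic $1$-forms $\omega_{pl}$. The sections $e_l=x^{j_l}v_l$ form an adapted basis of $(S\otimes\rho)^G$, and
$$\nabla^\rho e_l=\frac{a_l}{r_c}\frac{dt}t\,e_l+\sum_p\eta_{pl}\,e_p,\qquad\eta_{pl}=x^{j_l-j_p}\omega_{pl}.$$
The forms $\eta_{pl}$ are $G_H$-invariant. Write them in the basis $dt/t,dy_2,\dots,dy_n$. The coefficients are $G_H$-invariant, and have order at least $j_l-j_p>-m_c$ in $x$. The coefficient of $dt/t$ has order at least $j_l-j_p+1$. It follows that
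\begin{itemize}
\item all the coefficients are holomorphic functions of $(t,y)$;
\item if $a_l>a_p$, then all of them are divisible by $t$;
\item if $a_l=a_p$, then the coefficient of $dt/t$ is divisible by $t$.
\end{itemize}
On the local cover $w^{r_c}=t$, put $e'_l=w^{-a_l}e_l$. Then
\begin{equation}\label{holomorphic}
\nabla^\rho e'_l=\sum_pw^{a_p-a_l}\,\eta_{pl}\,e'_p.
\end{equation}
We have $dt/t=r_c\,dw/w$ and $|a_p-a_l|<r_c$. So the three properties above show that all the forms in \eqref{holomorphic} are holomorphic in $(w,y)$. In particular, the monodromy of $\cK_\rho$ around $\Delta_c=0$ has order dividing $r_c$.

Let $\Pi$ be the monodromy group of $\cK_\rho$. By the Riemann existence theorem, a finite quotient of $\Pi$ gives a Galois extension of $K$ which is unramified over $X^\circ$. Its ramification index at $c$ divides $r_c$, so it lies in $L'$ by Corollary \ref{largest}. Thus the kernel of $\pi_1(X^\circ)\to G'$ is trivial in every finite quotient of $\Pi$. The group $\Pi$ is finitely generated and linear, hence residually finite by Malcev's theorem. Therefore $\cK_\rho$ becomes trivial on $Y^\circ$.

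Consider the reflexive $A'$-module $N=\theta(S\otimes\rho)$. Over $Y^\circ$ it is the pullback of $(S\otimes\rho)^G$. So it carries a flat connection with regular singularities and trivial monodromy. Such a connection is algebraically trivial \cite[II, Th\'eor\`eme 5.9]{Del}. Hence $N[\Delta^{-1}]=S'[\Delta^{-1}]\otimes\tau$, where $\tau$ is the $G'$-module of horizontal sections, and $\cK_\rho\cong\cL_\tau$.

At a general point of $Y$ over $\Delta_c=0$, the sections $e'_l$ form a basis of $N$ by \eqref{inverse}. The connection \eqref{holomorphic} has no pole, so a basis of $\tau$ is also a local basis of $N$ there. Thus $N$ and $S'\otimes\tau$ agree at all height one primes, and $N=S'\otimes\tau$. By Lemma \ref{adjoint}(3), $S\otimes\rho=\iota N=\iota(S'\otimes\tau)$. Finally, $S\otimes\rho$ is an indecomposable $A$-module, since its fibre at the origin is irreducible. So $\tau$ is irreducible.
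\end{proof}

We also need the graded case of the Zariski--Lipman conjecture.

\begin{lem}\cite{Hoc}\label{Hochster}
Let $U$ be a finitely generated $\Z_{\geq0}$-graded domain with $U_0=\C$. If $\Der_\C U$ is a free $U$-module, then $U$ is a polynomial ring.
\end{lem}

\begin{thm}\label{comparison}
\begin{enumerate}
\item There is a bijection $\Irr G'\to\Irr_IG$, $\tau\mapsto\rho$, determined by $\iota(S'\otimes\tau)\cong S\otimes\rho$.
\item We have $S'=\C[V']$ for a representation $V'$ on which $G'$ acts as a complex reflection group. Its invariant ring is $R$, and its ramification index at each $\p$ is $r(\p)$.
\item Both $\iota$ and $\theta$ take projective modules to projective modules.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Proposition \ref{descent} gives a map $\rho\mapsto\tau$. It is injective because $\rho$ is the fibre of $\iota(S'\otimes\tau)$ at the origin. Given $\tau$, Proposition \ref{lowest} provides a surjection $\cK_\rho\to\cL_\tau$ with $\rho\in\Irr_IG$. Since $\cK_\rho$ is irreducible by Proposition \ref{descent}, this is an isomorphism, and $\rho$ maps to $\tau$.

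(2) We show that $S'$ is a polynomial ring. Suppose first that $r_c\geq2$ for all $c$. Since $S'$ does not depend on $I$, we may take $I_c=\{0,1,\dots,r_c-1\}$. The reflexive modules $\Der S$ and $\Der S'$ give two parabolic modules inside $\Der K$. Both agree with $\Der R$ over $X^\circ$. In the coordinates \eqref{coords},
$$\partial_x=m_c\,x^{-1}\,t\partial_t,\qquad\partial_w=r_c\,w^{-1}\,t\partial_t.$$
So both have the adapted basis $t\partial_t,\partial_{y_2},\dots,\partial_{y_n}$, with weights $1,0,\dots,0$. Hence $\iota(\Der S')=\Der S=S\otimes V$. The irreducible summands of $V$ lie in $\Irr_IG$. By (1) and Lemma \ref{adjoint}(2), $\Der S'$ is free over $S'$. So $S'$ is a polynomial ring by Lemmas \ref{grading} and \ref{Hochster}.

Whenever $S'$ is a polynomial ring, a $G'$-stable graded complement of $(S'_+)^2$ in $S'_+$ makes the action linear. The invariant ring $R$ is regular, so $G'$ is a reflection group by the Chevalley--Shephard--Todd theorem.

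In general, let $\widetilde L$, $\widetilde G$ and $\widetilde S$ be the objects attached to $\widetilde r_c=\max(r_c,2)$. Let $G_0\subset\widetilde G$ be the normal subgroup generated by the inertia groups over those $c$ for which $r_c=1$. By Corollary \ref{largest}, $L'\subset\widetilde L$, and $L'$ is fixed by $G_0$. The same corollary gives $\widetilde L^{G_0}\subset L'$. Thus $S'=\widetilde S^{G_0}$. Since $G_0$ is generated by reflections, $S'$ is a polynomial ring.

(3) The assertion for $\iota$ follows from (1). Let $M$ be a projective $A$-module. By Lemma \ref{adjoint}(2), there are isomorphisms of $R$-modules
$$\theta M\cong\Hom_{A'}(A',\theta M)\cong\Hom_A(\iota A',M).$$
The $A$-modules $\iota A'$ and $M$ are projective, and $A$ is free over $R$. So $\theta M$ is projective over $R$, and is therefore a maximal Cohen--Macaulay $S'$-module. By (2) it is projective over $S'$, and hence over $A'$.
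\end{proof}

Note that $G'$ is the only reflection group with invariant ring $R$ and ramification indices $r$. Indeed, for any such group, acting on $V''$, Corollary \ref{largest} and purity give a finite \'etale map $V'\to V''$. It is an isomorphism because $V''$ is simply connected.

\subsection{The resolution given by the reflection arrangement}

We can now prove the main theorem, in a more general form. Assume that $G\neq1$, choose integers $0<b_c<m_c$, and put
$$f=\prod_cz_c^{b_c},\qquad r_c=2,\qquad I_c=\{0,b_c\}.$$
The choice $b_c=1$ gives $f=z$, and the choice $b_c=m_c-1$ gives the Jacobian of $G$. All reflections of $G'$ now have order two. Let $z'\in S'$ be the reduced equation of its arrangement.

Let $\chi$ be the linear character of $G$ such that $gf=\chi(g)^{-1}f$. Its weight at $c$ is $b_c$, so $\chi\in\Irr_IG$. If $f=z$, then $\chi=\det$. For a reflexive $A$-module $M$ and a representation $\rho$, define $R/(\Delta)$-modules
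$$C(M)=(M/fM)^G,\qquad C_\rho=C(S\otimes\rho).$$
Then $S/(f)\cong C(A)\cong\bigoplus_{\rho\in\Irr G}C_\rho^{\oplus\dim\rho}$. If $E=M^G$, then reflexivity gives
\begin{equation}\label{cokernel}
C(M)=E/(fM)^G,\qquad(fM)^G=E\cap\bigcap_cE^c_{b_c}.
\end{equation}
So $C(M)$ depends only on $\theta M$, and
\begin{equation}\label{same}
C(M)=C(\iota\theta M)=(\theta M/z'\theta M)^{G'}.
\end{equation}

The next lemma is a form of Eisenbud's description of modules over a hypersurface \cite{Eis}; compare \cite[Theorem C]{BFI20}.

\begin{lem}\label{full}
Let $M$ and $N$ be projective $A$-modules with weights in $I$. Then the map
$$\Hom_A(M,N)\to\Hom_{R/(\Delta)}(C(M),C(N))$$
is surjective. Its kernel consists of the morphisms which factor through $\add(S\otimes\chi)$.
\end{lem}

\begin{proof}
Put $E=M^G$ and $F=N^G$. The chain of $E$ at $c$ has only the terms $E_c$, $E^c_{b_c}$ and $\Delta_cE_c$, and the same holds for $F$. By \eqref{cokernel}, a morphism $M\to N$ is therefore the same as an $R$-linear map $h:E\to F$ with $h((fM)^G)\subset(fN)^G$. Since $E$ is projective over $R$, every map $C(M)\to C(N)$ lifts to such an $h$.

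The module $S\otimes\chi$ corresponds to $R$ with the single weight $b_c$ at each $c$. Hence $C_\chi=0$. If $C(h)=0$, then $h(E)\subset(fN)^G$, and $h$ factors as $M\to E\otimes_R(S\otimes\chi)\to N$. Here the first morphism is the identity on $E$.
\end{proof}

\begin{thm}\label{main}
Let $G\neq1$ be a complex reflection group, and let $f$ be as above.
\begin{enumerate}
\item The modules $C_\rho$ with $\rho\in\Irr_IG\setminus\{\chi\}$ are indecomposable, pairwise nonisomorphic, maximal Cohen--Macaulay $R/(\Delta)$-modules. The module $S/(f)$ is a direct sum of copies of them, and each of them occurs.
\item We have $\add S/(f)=\add S'/(z')$ over $R/(\Delta)$.
\item The ring $\End_{R/(\Delta)}(S/(f))$ is an NCR of $R/(\Delta)$. Its global dimension is at most $n$, and equals $n$ if $G$ has at least two reflecting hyperplanes.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\sigma\in\Irr G$. By Theorem \ref{comparison}(3), the graded module $\iota\theta(S\otimes\sigma)$ is projective. Its weights lie in $I$, so it is a direct sum of modules $S\otimes\rho$ with $\rho\in\Irr_IG$. By \eqref{same}, $C_\sigma$ is the direct sum of the corresponding $C_\rho$. This gives the decomposition of $S/(f)$. Each $C_\rho$ is a summand of $S/(f)$, so it is maximal Cohen--Macaulay.

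Let $\rho\in\Irr_IG\setminus\{\chi\}$. An endomorphism of $S\otimes\rho$ which factors through $\add(S\otimes\chi)$ is zero on the fibre at the origin. By Lemma \ref{full}, $\End(C_\rho)$ is thus a nonzero graded quotient of the connected graded algebra $\End_A(S\otimes\rho)$. So $C_\rho$ is indecomposable. If $C_\rho\cong C_\sigma$ with $\sigma\in\Irr_IG\setminus\{\chi\}$, lift this isomorphism and its inverse by Lemma \ref{full}. The lifts are inverse to each other on the fibres at the origin, so $\rho\cong\sigma$.

(2) If $\tau$ corresponds to $\rho$ in Theorem \ref{comparison}(1), then $C_\rho\cong(S'/(z')\otimes\tau)^{G'}$ by \eqref{same}. Now apply (1).

(3) The module $S/(f)$ is faithful, because the trivial representation contributes the summand $R/(\Delta)$. Put
$$P=\bigoplus_{\rho\in\Irr_IG}S\otimes\rho,\qquad\Lambda=\End_A(P),$$
and let $e\in\Lambda$ be the projection onto $S\otimes\chi$. By Lemma \ref{full},
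$$\overline\Lambda:=\Lambda/\Lambda e\Lambda\cong\End_{R/(\Delta)}(C(P)).$$
By (1), this ring is Morita equivalent to $\End_{R/(\Delta)}(S/(f))$. By Lemma \ref{adjoint}(2) and Theorem \ref{comparison}, $\Lambda$ is Morita equivalent to $A'$, and so $\gld\Lambda=n$.

We have $e\Lambda e=R$, and the $R$-modules $\Lambda e$ and $e\Lambda$ are free. The multiplication map $\Lambda e\otimes_Re\Lambda\to\Lambda$ becomes an isomorphism over $K$, since $\Lambda\otimes_RK$ is a matrix algebra over $K$. Its source is torsion-free, so it is injective. Hence the idempotent ideal $\Lambda e\Lambda$ is projective on both sides. It follows that $\Tor^\Lambda_i(\overline\Lambda,\overline\Lambda)=0$ for $i>0$. Therefore $\Ext_{\overline\Lambda}$ and $\Ext_\Lambda$ agree on $\overline\Lambda$-modules, and $\gld\overline\Lambda\leq n$.

Suppose that $G$ has at least two reflecting hyperplanes. Then $\det$ is not a summand of $V$. So $1$, $\det$ and a nontrivial irreducible summand of $V$ are three distinct representations with weights in $\{0,1\}$. By Theorem \ref{comparison}(1) for these weights, there is $\tau\in\Irr G'$ other than $1$ and $\det$.

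The character of $G'$ corresponding to $\chi$ has weight $1$ at every $c$, so it is $\det$. Thus $\overline\Lambda$-modules correspond to the $A'$-modules in which $\det$ does not occur. Since $\det^2=1$ on $G'$, the simple modules $\tau$ and $\tau\otimes\det$ at the origin are of this kind. The Koszul complex gives $\Ext^n_{A'}(\tau,\tau\otimes\det)\neq0$. Hence $\gld\overline\Lambda=n$.
\end{proof}

Theorem \ref{intro-main} is the case $f=z$. Here are some examples.

\begin{ex}
Let $G$ have rank two. By \cite[Theorem 4.22]{BFI20}, every maximal Cohen--Macaulay $R/(\Delta)$-module lies in $\add S'/(z')$. By Theorem \ref{main}(2), the same is true of $\add S/(z)$. This was proved for $G(m,p,2)$ in \cite{May}, and it now holds for all the exceptional groups $G_4,\dots,G_{22}$. For $G_4$ the discriminant is a cusp and $G'=\mathfrak S_3$. Three of the seven irreducible representations have weights in $\{0,1\}$, namely $1$, $\det$ and $V$. The summands of $S/(z)$ are $C_1=R/(\Delta)$ and its normalization $C_V$.
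\end{ex}

\begin{ex}
For $G=G(dp,p,n)$ with $d\geq2$, we have $G'=G(2p,p,n)$. The groups $G_{25}$, $G_{26}$ and $G_{32}$ have the same discriminants as the Coxeter groups of types $A_3$, $B_3$ and $A_4$ \cite{OS}. These Coxeter groups have $5$, $10$ and $7$ irreducible representations. So $S/(z)$ has $4$, $9$ and $6$ nonisomorphic indecomposable summands, and its endomorphism ring has global dimension $3$, $3$ and $4$, respectively.
\end{ex}

\section{Applications to derived categories of orbifolds}

In this section we apply Theorem \ref{comparison} to arbitrary finite stabilizers. We begin with Kawamata's definition.

\begin{defn}\cite[Definition 2.1]{Kaw05}
Let $X$ be a normal variety, and let $B=\sum_D(1-1/m_D)D$, where $D$ runs over the prime divisors and $m_D\in\Z_{>0}$. The pair $(X,B)$ is of \emph{quotient type} if there is a quasi-finite surjective morphism $q:W\to X$, with $W$ smooth and possibly disconnected, such that $q^*(K_X+B)=K_W$.
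\end{defn}

Such a pair determines a smooth separated Deligne--Mumford stack $p:\cX\to X$. It has coarse space $X$, trivial generic stabilizer, and a stabilizer of order $m_D$ along $D$. \'Etale locally near a point of $X$, the morphism $p$ is the pullback of $[V/\Gamma]\to V/\Gamma$, for a finite group $\Gamma\subset\GL(V)$, along an \'etale map which sends the point to the origin. By Lemma \ref{parabolic} and \'etale descent, reflexive sheaves on $\cX$ are the same as parabolic sheaves of type $(m_D)$ on $X$.

Let $B'=\sum_D(1-1/r_D)D$ with $1\leq r_D\leq m_D$. We define $\iota$ by the integers $i_D(a)=\lfloor am_D/r_D\rfloor$, which is the rounding used in \cite{Kaw05}.

\begin{lem}\label{global}
If $(X,B)$ is of quotient type, then so is $(X,B')$. If $p':\cX'\to X$ is its stack, then $\iota$ takes vector bundles on $\cX'$ to vector bundles on $\cX$.
\end{lem}

\begin{proof}
Both assertions are \'etale local on $X$. The components of the branch divisor of $V\to V/\Gamma$ are the images of the reflecting hyperplanes, and they are analytically irreducible at the origin. So, on a small \'etale neighbourhood, $B'$ is pulled back from $V/\Gamma$. We may therefore assume that $X=V/\Gamma$, and that $r$ is a $\Gamma$-invariant function on the reflecting hyperplanes.

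Let $G$ be the normal subgroup of $\Gamma$ generated by reflections. If $G=1$, then $B=B'=0$ and there is nothing to prove. Otherwise we use the notation of Section 1 for $G$ and $r$. The group $\Gamma/G$ acts on $R$ and preserves $r$. So every conjugate of $L'$ over $\C(X)=K^{\Gamma/G}$ is admissible. By Corollary \ref{largest}, $L'$ is Galois over $\C(X)$. Let $\Gamma'\supset G'$ be the Galois group. Then $X=V'/\Gamma'$, and $V'$ is smooth by Theorem \ref{comparison}(2). The map $V/G\to X$ is \'etale in codimension one, so $V'\to X$ has ramification index $r_D$ along each $D$. Hence $(X,B')$ is of quotient type, and $\cX'=[V'/\Gamma']$.

For the same reason, an adapted basis on $X$ remains adapted on $V/G$. By \eqref{inverse}, $\iota$ commutes with restriction from $\Gamma'$ to $G'$ and from $\Gamma$ to $G$. The module $S'\#\Gamma'$ is free over $A'$, so $\iota(S'\#\Gamma')$ is projective over $S$ by Theorem \ref{comparison}(3). \'Etale locally on $X$, every vector bundle on $\cX'$ is a summand of a sum of copies of the bundle given by $S'\#\Gamma'$. The second assertion follows.
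\end{proof}

\begin{thm}\label{DK}
Let $(X,B)$ be a quasi-projective pair of quotient type, and let $B'\leq B$ be as above. Then $(X,B')$ is of quotient type, and the following hold.
\begin{enumerate}
\item There is an exact functor $\Phi:\coh\cX'\to\coh\cX$ which induces a fully faithful functor $\Db(\coh\cX')\to\Db(\coh\cX)$.
\item There is a semiorthogonal decomposition
$$\Db(\coh\cX)=\big\langle\Db(\coh\overline\Lambda),\ \Phi\,\Db(\coh\cX')\big\rangle.$$
Here $\overline\Lambda$ is a coherent sheaf of $\cO_X$-algebras whose stalks have finite global dimension. It is a Cohen--Macaulay sheaf with the same support as $B-B'$.
\item Suppose that $B'$ is obtained by replacing a single $m_D$ by $m_D-1$. Then $\overline\Lambda$ is an $\cO_D$-order in a matrix algebra over $\C(D)$.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion is in Lemma \ref{global}.

(1) Call a vector bundle $\cG$ on $\cX$ a generator if each of its fibres contains every irreducible representation of the stabilizer. Generators exist: the stabilizers have bounded order and act faithfully on the tangent spaces, so a large sum of tensor powers of the tangent bundle will do. Choose a generator $\cG'$ on $\cX'$. By Lemma \ref{global}, $\iota\cG'$ is a vector bundle, so we may choose a generator $\cG$ on $\cX$ which has $\iota\cG'$ as a summand. Put
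$$\Lambda=p_*\mathcal{E}nd(\cG),\qquad\Lambda'=p'_*\mathcal{E}nd(\cG').$$
On a chart as above, a generator is a progenerator over the skew group algebra. Hence $p_*\mathcal{H}om(\cG,-)$ identifies $\coh\cX$ with the category $\coh\Lambda$ of coherent right $\Lambda$-modules. In the same way, $\coh\cX'\simeq\coh\Lambda'$.

Let $e\in\Lambda$ be the projection onto $\iota\cG'$. By Lemma \ref{adjoint}(2), $e\Lambda e=\Lambda'$. The sheaf $\Lambda$ is maximal Cohen--Macaulay over $\cO_X$, and so are its summands $e\Lambda$ and $\Lambda e$. Now $\Lambda'$ is \'etale locally Morita equivalent to the skew group algebra of a regular ring. Over such an algebra, maximal Cohen--Macaulay modules are projective. Therefore $e\Lambda$ and $\Lambda e$ are locally projective over $\Lambda'$.

It follows that $\Phi=-\otimes_{\Lambda'}e\Lambda$ is exact. Its right adjoint $\Psi:M\mapsto Me$ is also exact, and the unit $\mathrm{id}\to\Psi\Phi$ is an isomorphism. An adjunction between exact functors passes to the bounded derived categories, with the same unit. This proves (1).

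(2) Put $\overline\Lambda=\Lambda/\Lambda e\Lambda$. The sheaf $\Lambda e\otimes_{\Lambda'}e\Lambda$ is locally projective over $\Lambda$ on both sides, so it is torsion-free. Its map to $\Lambda$ is an isomorphism at the generic point. We obtain an exact sequence
\begin{equation}\label{stratifying}
0\to\Lambda e\otimes_{\Lambda'}e\Lambda\to\Lambda\to\overline\Lambda\to0.
\end{equation}
It gives $\overline\Lambda\otimes^{\mathbf L}_\Lambda\overline\Lambda=\overline\Lambda$. So the restriction $\Db(\coh\overline\Lambda)\to\Db(\coh\Lambda)$ is fully faithful, and the stalks of $\overline\Lambda$ have global dimension at most $\dim X$. The functor $\Psi$ vanishes on $\overline\Lambda$-modules, which gives the semiorthogonality. For $M\in\Db(\coh\Lambda)$, the sequence \eqref{stratifying} gives a triangle
$$\Phi\Psi M\to M\to M\otimes^{\mathbf L}_\Lambda\overline\Lambda\to\Phi\Psi M[1],$$
so the two subcategories generate.

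The first two terms of \eqref{stratifying} are maximal Cohen--Macaulay, and $\overline\Lambda$ is torsion. Hence $\overline\Lambda$ is zero or Cohen--Macaulay of pure codimension one. At the generic point of $D$, an adapted basis splits $\cG$ into parabolic modules of rank one. All $m_D$ weights occur, and the weights of $\iota\cG'$ are exactly those in $I_D$. A composite $\cO_{X,D}\to\cO_{X,D}\to\cO_{X,D}$ of morphisms from weight $j$ to a weight $j'\neq j$ and back is divisible by a uniformizer, and the uniformizer itself is such a composite. So $\overline\Lambda$ is nonzero at this point if and only if $r_D<m_D$.

(3) In this case exactly one weight at $D$ lies outside $I_D$. By the last computation, the stalk of $\overline\Lambda$ at the generic point of $D$ is a matrix algebra over $\C(D)$. Since $\overline\Lambda$ has no other associated point, it embeds in this algebra.
\end{proof}

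We may lower the integers $m_D$ one step at a time, until the boundary is zero.

\begin{cor}\label{SOD}
Let $(X,B)$ be a quasi-projective pair of quotient type, and let $\cX_0$ be the stack of $(X,0)$. Then $\Db(\coh\cX)$ has a semiorthogonal decomposition into $\Db(\coh\cX_0)$ and $m_D-1$ further components for each prime divisor $D$. Each of these is the derived category of a Cohen--Macaulay $\cO_D$-order of finite global dimension in a matrix algebra over $\C(D)$.
\end{cor}

For root stacks along smooth or simple normal crossing divisors, decompositions of this kind are due to Ishii and Ueda \cite{IU} and to Bergh, Lunts and Schn\"urer \cite{BLS}. Corollary \ref{SOD} puts no condition on the singularities of the branch divisor.

\begin{ex}
Let $\cX=[\C^3/G_{25}]$. Then $X=\C^3$ and $B=\frac23D$, where $D$ is the swallowtail. For $B'=\frac12D$ we get $\cX'=[\C^3/\mathfrak S_4]$. Since $2$ does not divide $3$, there is no morphism $\cX\to\cX'$ over $X$. Theorem \ref{DK} nevertheless embeds $\Db(\coh\cX')$ in $\Db(\coh\cX)$. The group $G_{25}$ has $24$ irreducible representations. The three components in Corollary \ref{SOD} are given by two orders on the swallowtail and by $X$ itself, and they have $19$, $4$ and $1$ simple objects at the origin.
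\end{ex}

\end{document}
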